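\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sdp}{sdp}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\R}{\mathbb R}
\newcommand{\psd}[1]{\mathbb S_+^{#1}}
\newcommand{\PM}{\mathrm{PM}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}

\title{The optimal size of an SDP for approximate matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\citet{BBH} proved that symmetric semidefinite programs (SDPs) for the matching problem have exponential size, and \citet{OAI} recently removed the symmetry assumption. Neither result identifies the exponent. We determine the exponent for approximate matching, with no symmetry assumption. For every fixed $0<\varepsilon<1/9$, the smallest SDP that approximates matching on $n$ vertices within a factor $1-\varepsilon$ has size $n^{\lceil(1/\varepsilon-1)/4\rceil}$, up to polylogarithmic factors. When $\varepsilon\to0$ and $\varepsilon n\to\infty$, its size is $(\varepsilon n)^{(1/4+o(1))/\varepsilon}$. The exponential bound for exact and nearly exact formulations is a special case of our lower bound.

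The lower bound rests on a nearly lossless estimate for square roots of averaged positive semidefinite matrices. The upper bound compresses a sum of squares certificate by hashing.
\end{abstract}

\section{Introduction}

\citet{Yan} proved an exponential lower bound on symmetric linear programs for the matching problem, and \citet{Rot} proved one for all linear programs. The theory of semidefinite programs has followed the same course. The main theorem of \citet{BBH} states that a coordinate-symmetric SDP for perfect matching with relative error below $1/(n-1)$ has size at least $2^{\alpha n}$, for some constant $\alpha>0$. A bound of this form without symmetry was obtained by \citet{OAI}.

These results concern error $O(1/n)$, and they leave the constant in the exponent unspecified. For constant error $\varepsilon$, polynomial size is enough. One keeps the odd set inequalities of \citet{Edm} for sets of fewer than $1/\varepsilon$ vertices, which gives a linear program of size roughly $n^{1/\varepsilon}$. We show that the best exponent for an SDP is one quarter of this. Let $\sdp(n,\varepsilon)$ be the least size of an SDP relaxation that approximates maximum weight perfect matching on $K_n$ within a factor $1-\varepsilon$.

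\begin{theorem}\label{thm:intro}
For every fixed $0<\varepsilon<1/9$,
\[
\sdp(n,\varepsilon)=n^{\lceil(1/\varepsilon-1)/4\rceil}\,(\log n)^{\pm O(1)} .
\]
If $\varepsilon\to0$ and $\varepsilon n\to\infty$, then $\sdp(n,\varepsilon)=(\varepsilon n)^{(1/4+o(1))/\varepsilon}$.
\end{theorem}

For example, size $n^{3+o(1)}$ achieves the factor $12/13$, while any better constant factor needs size $n^{4-o(1)}$. The linear program above uses $\Theta(n^{11})$ inequalities to reach $12/13$.

\subsection*{Related work}

For linear programs, \citet{BP} extended Rothvo\ss's bound to error $O(1/n)$. \citet{Sin} then proved that error $\varepsilon\ge 2/n$ requires $\binom{n}{\Omega(1/\varepsilon)}$ inequalities. \citet{KPT} used hashing to show that asymmetric linear programs can be much smaller than symmetric ones for matchings with few edges.

General SDP lower bounds by reduction to sum of squares degree were introduced by \citet{LRS}. \citet{KL} recently strengthened that reduction for constraint satisfaction problems. The exponent in their size bound is a constant fraction of the optimal one. For matching, the relevant degree bound is due to \citet{Gri}, and we use the quantitative form given by \citet{Pot}.

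The work closest to ours is \citet{OAI}. It proves that the matrix $|M\cap\delta(U)|-1+\rho$, indexed by odd sets $U$ and perfect matchings $M$, has psd rank $2^{\Omega(n)}$ for every fixed $0<\rho<1$. The proof averages the factors of the odd sets one cell at a time, and controls the Frobenius norm of a weighted Gram matrix. We use the same scheme of building a Gram matrix one coordinate at a time.

\subsection*{Contribution}

Our main result is the following lower bound. Logarithms are to base $2$.

\begin{theorem}[Main]\label{thm:lower}
There is an absolute constant $C$ with the following property. Let $d\ge2$ be an integer, let $n\ge8d$ be even, and put $\Lambda=\log(n/d)$. If $0\le\varepsilon\le(1-\Lambda^{-d})/(4d-3)$, then
\[
\sdp(n,\varepsilon)\ \ge\ (n/d)^d\,\Lambda^{-Cd}.
\]
\end{theorem}

Take $d=\lfloor n/D\rfloor$ for a large constant $D$. The theorem then gives size $2^{\Omega(n)}$ for all $\varepsilon\le1/(n-1)$, which recovers the theorem of \citet{BBH} without symmetry. Our second result shows that the exponent $d$ cannot be improved.

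\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ such that for all integers $d\ge3$ and all even $n\ge8d$,
\[
\sdp\Bigl(n,\frac1{4d+1}\Bigr)\ \le\ (Cn/d)^d\,(\log n)^9 .
\]
\end{theorem}

To deduce Theorem~\ref{thm:intro}, let $d=\lceil(1/\varepsilon-1)/4\rceil$, so that $1/(4d+1)\le\varepsilon<1/(4d-3)$. Both upper bounds follow from Theorem~\ref{thm:upper}. For fixed $\varepsilon$ and large $n$, Theorem~\ref{thm:lower} applies with this $d$. For varying $\varepsilon$ it applies with $d-1$ in place of $d$, because $(4d-7)\varepsilon<1-3^{1-d}$ and $\Lambda\ge3$.

The lower bound cannot afford to lose a constant factor in the exponent, and this shapes its proof in two ways. First, we average the factors of the matchings and measure Gram matrices in a Schatten norm very close to the trace norm. Each unit of degree then costs almost a full factor $n/d$ in size. Second, this averaging yields sum of squares certificates only on sparse graphs, whereas the sharp degree bound is known for the clique. We pass from sparse graphs to the clique by repeatedly squaring the number of edges per vertex. The degree of the certificate hardly grows along the way.

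For the upper bound, we replace the variables of a degree $2d$ certificate by the bits of the membership data structure of \citet{BMRV}. The resulting errors are local, and so a few linear inequalities control them.

Our two bounds differ by a factor $\Lambda^{O(d)}$. In particular, we do not determine the base of the exponential when $\varepsilon n$ is bounded, as it is for exact formulations.

\section{SDP relaxations}

We write $\psd r$ for the cone of real positive semidefinite (psd) $r\times r$ matrices and $\Sym(q)$ for the permutation group of $[q]=\{1,\dots,q\}$. The Euclidean or Frobenius norm is $\|\cdot\|$, and the Schatten $p$-norm is $\|\cdot\|_p$. The falling factorial is $a^{\underline t}$. Expectations are uniform unless we say otherwise. We identify a matching with its incidence vector. The set of edges inside $U\subseteq[n]$ is $E[U]$, and $\PM(n)$ is the convex hull of the perfect matchings of $K_n$.

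\begin{definition}
An \emph{SDP relaxation of size $r$} is a set $Q\supseteq\PM(n)$ that is an affine image of an affine slice of $\psd r$. It \emph{approximates within a factor $1-\varepsilon$} if
\[
(1-\varepsilon)\sup_{x\in Q}\langle w,x\rangle\le\max_{x\in\PM(n)}\langle w,x\rangle
\]
for all nonnegative edge weights $w$.
\end{definition}

We need the usual correspondence with psd factorizations \citep{GPT,BPZ}, together with a rescaling in the spirit of \citet{BDP}.

\begin{lemma}\label{lem:factor}
Let $(f_i)$ be a finite family of affine functions of the edge variables.
\begin{enumerate}
\item Suppose all $f_i$ are nonnegative on an SDP relaxation of size $r_0$. Then for some $r\le r_0+1$ there are $A_i,B_M\in\psd r$ such that, for all $i$ and all perfect matchings $M$,
\[
f_i(M)=\Tr(A_iB_M),\qquad \Tr B_M\le r,\qquad \Tr A_i\le\max_{M'}f_i(M').
\]
\item Suppose $f_i(M)=\Tr(A_iB_M)$ with $A_i,B_M\in\psd r$, and the family includes every coordinate $x_e$. Then there is an SDP relaxation of size $r$ on which the degree equations hold and all $f_i$ are nonnegative.
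\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, pass to the smallest face of the cone that contains the feasible set, so that Slater's condition holds. By duality, each $f_i$ has the form $X\mapsto\Tr(A_i'X)+\mu_i$ on the slice, with $A_i'\succeq0$ and $\mu_i\ge0$. Take $A_i=A_i'\oplus\mu_i$ and $B_M=X^M\oplus1$, where $X^M$ is a feasible preimage of $M$. Restrict all matrices to the range of $\sum_MB_M$. After a change of basis, the identity matrix maximizes the determinant over the convex hull of the $B_M$. First order optimality gives $\Tr B_M\le r$. Since the identity lies in this hull, $\Tr A_i$ is an average of values of $f_i$.

For the second part, take the set of all $x$ that satisfy the degree equations and for which some $X\in\psd r$ has $f_i(x)=\Tr(A_iX)$ for all $i$.
\end{proof}

The lower bound uses only the objectives $|M\cap E[U]|$ and the factorization in the first part. It therefore also holds in the framework of \citet{BBH}, where each objective has its own linearization.

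\section{The lower bound for perfect matching}

Throughout this section $d\ge2$ and $m=4d-3$.

\subsection{Odd cliques have no low-degree refutation}

Let $s=(m-1)/2=2d-2$. For a function $f$ on the matchings $x$ of $K_m$, let $\E_jf$ be its mean over the matchings with $j$ edges. We extrapolate these means to $j=m/2$:
\[
\pE f=\sum_{j=0}^sc_j\E_jf,\qquad c_j=\prod_{0\le i\le s,\ i\ne j}\frac{m/2-i}{j-i}.
\]
We have $\pE1=1$ and $\pE|x|=m/2$. Moreover $|c_j|\le(s+1)\binom sj$, so $\sum_j|c_j|\le2^m$. The following lemma and the symmetry argument behind it are due to \citet{Pot}. We include a proof for completeness.

\begin{lemma}\label{lem:pseudo}
If $F$ is a polynomial of degree at most $d-1$ in the edge variables, then $\pE F^2\ge0$.
\end{lemma}

\begin{proof}
For a matching $T$ with $t$ edges, let $x_T=\prod_{e\in T}x_e$. Then $\E_jx_T=2^tj^{\underline t}/m^{\underline{2t}}$, and hence
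\begin{equation}\label{eq:moments}
\pE x_T=\prod_{i=0}^{t-1}\frac1{m-1-2i}.
\end{equation}
It follows that $\pE[g\cdot(1-\sum_vx_{uv})]=0$ for every vertex $u$ and every $g$ of degree less than $s$.

The form $F\mapsto\pE F^2$ on functions of degree at most $d-1$ is invariant under $\Sym(m)$. Suppose it has a negative eigenspace, with respect to the standard inner product. Some monomial has a nonzero orthogonal projection $F$ onto that eigenspace. Then $\pE F^2<0$, and $F$ is invariant under the permutations of $[m]\setminus W$ for some set $W$ of $s$ vertices.

Average the monomials of $F$ over these permutations. This writes $F$ as a polynomial of degree at most $d-1$ in the variables of $E[W]$, the sums $\sum_{v\notin W}x_{uv}$ for $u\in W$, and the sum of the variables of $E[[m]\setminus W]$. Modulo the degree equations, each of these sums is an affine function of the variables of $E[W]$. By the first paragraph, making these substitutions does not change $\pE F^2$. We may thus assume that $F$ depends only on $x\cap E[W]$.

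It remains to show that $\pE$ is nonnegative on the indicator of $x\cap E[W]=T$, for each matching $T\subseteq E[W]$. Keep $W$ and $t=|T|$ fixed. By inclusion--exclusion and \eqref{eq:moments}, this value is a rational function of $m$. For large even $m$, that function is the probability that a random perfect matching of $K_m$ meets $E[W]$ in $T$. It therefore equals
\[
(m-s)^{\underline{s-2t}}\Big/\prod_{i=0}^{s-t-1}(m-1-2i).
\]
At $m=2s+1$ all factors are positive, a contradiction.
\end{proof}

\subsection{Averaged psd matrices have low-degree square roots}

In this subsection $0<\eta\le1$ and $p=1+\eta$. For psd matrices $P,Q$ of the same order, define
\[
\beta(P,Q)=\min\{\|X-Y\|_{2p}: X^\top X=P,\ Y^\top Y=Q\},
\]
where $X$ and $Y$ may have any common number of rows. After padding with zero rows, any two factors of $P$ differ by an orthogonal matrix on the left. So the minimum is attained for any prescribed $X$ with enough zero rows, and $\beta$ satisfies the triangle inequality. The function $\beta^2$ is jointly convex. To see this, stack the factors and apply the triangle inequality to $\|X-Y\|_{2p}^2=\|(X-Y)^\top(X-Y)\|_p$.

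\begin{lemma}\label{lem:bregman}
We have $\eta\,\beta(P,Q)^{2p}\le\Tr\bigl[P^p-Q^p-pQ^{p-1}(P-Q)\bigr]$.
\end{lemma}

\begin{proof}
We use the inequality of Birman, Koplienko and Solomyak \citep[see][]{And}. It says that for psd $A,B$ and $0<a\le1$, every unitarily invariant norm of $A^a-B^a$ is at most that of $|A-B|^a$. With $a=1/p$ this gives
\[
\beta(P,Q)^{2p}\le\|P^{1/2}-Q^{1/2}\|_{2p}^{2p}\le\Tr(P^{p/2}-Q^{p/2})^2 .
\]
If $(a_i,u_i)$ and $(b_k,v_k)$ are the eigenpairs of $P$ and $Q$, then $\Tr f(P)g(Q)=\sum_{i,k}\langle u_i,v_k\rangle^2f(a_i)g(b_k)$. It therefore suffices to note that for $a,b\ge0$,
\[
a^p-b^p-pb^{p-1}(a-b)-\eta(a^{p/2}-b^{p/2})^2=(2-p)a^p+2(p-1)(ab)^{p/2}-pab^{p-1}\ge0,
\]
by the weighted AM--GM inequality.
\end{proof}

We first treat a single permutation. For $G\colon\Sym(q)\to\psd r$ and $z=(u,\ell)\in[q]^2$, let $G(z)=\E[G(\pi)\mid\pi(u)=\ell]$. Denote the standard basis of $\R^{1+q^2}$ by $e_*$ and $(e_z)$.

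\begin{lemma}\label{lem:one}
Let $q\ge2$ and $\nu=(\E\|G(\pi)\|_p^p)^{1/p}$. There is a psd matrix $G'$ of order $(1+q^2)r$ with $\|G'\|_p\le9q^\eta\nu/\eta$ such that
\[
G(z)=V_z^\top G'V_z\quad\text{for all }z,\qquad\text{where }V_z=(e_*+\sqrt q\,e_z)\otimes I_r .
\]
\end{lemma}

\begin{proof}
Reveal the values of a random $\pi$ one position at a time, in random order. Let $\sigma_t$ be the partial map seen after $t$ steps, and let $G(\sigma)$ be the mean of $G$ over the extensions of $\sigma$. The matrices $G(\sigma_t)$ form a martingale. Hence the linear term in Lemma~\ref{lem:bregman} has mean zero, and
\[
\eta\sum_t\E\beta\bigl(G(\sigma_{t+1}),G(\sigma_t)\bigr)^{2p}\le\nu^p .
\]
By Jensen's inequality, some $t\in\{0,\dots,q-2\}$ satisfies
\[
\E\beta\bigl(G(\sigma_{t+1}),G(\sigma_t)\bigr)^2\le\kappa:=\nu\,(\eta(q-1))^{-1/p}.
\]

Choose $u\ne u'$ and $\ell$ at random. Then choose a random partial injection $\sigma$ of size $t$ whose domain avoids $u,u'$ and whose image avoids $\ell$. Each of the pairs $(\sigma,\sigma\cup\{u\mapsto\ell\})$ and $(\sigma,\sigma\cup\{u'\mapsto\ell\})$ is distributed as $(\sigma_t,\sigma_{t+1})$. The triangle inequality gives
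\[
\E\beta\bigl(G(\sigma\cup\{u\mapsto\ell\}),G(\sigma\cup\{u'\mapsto\ell\})\bigr)^2\le4\kappa .
\]
The means of the two arguments over $\sigma$ are $G(u,\ell)$ and $G(u',\ell)$. So convexity gives $\E\beta(G(u,\ell),G(u',\ell))^2\le4\kappa$, and this remains true if we allow $u'=u$. The mean of $G(u',\ell)$ over all $u'$ is $\bar G=\E G(\pi)$. Using convexity again, we get $\E_z\beta(G(z),\bar G)^2\le4\kappa$.

Fix a factor $X$ of $\bar G$ and factors $Y_z$ of $G(z)$ with $\|Y_z-X\|_{2p}=\beta(G(z),\bar G)$. Let $J$ be the block row consisting of $X$ and the matrices $(Y_z-X)/\sqrt q$, and put $G'=J^\top J$. Then $JV_z=Y_z$, and
\[
\|G'\|_p=\|JJ^\top\|_p\le\|\bar G\|_p+q\E_z\|Y_z-X\|_{2p}^2\le\nu+4q\kappa\le9q^\eta\nu/\eta .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:root}
Let $q_1,\dots,q_m\ge2$, and let $B\colon\prod_i\Sym(q_i)\to\psd r$ satisfy $\Tr B(\pi)\le K$ for all $\pi$. There are matrix-valued functions $H_S(u_S,\ell_S)$, for $S\subseteq[m]$, whose sum $H$ satisfies
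\[
H(u,\ell)^\top H(u,\ell)=\E[B(\pi)\mid\pi_i(u_i)=\ell_i\text{ for all }i]\qquad\text{for all }u,\ell\in\textstyle\prod_i[q_i],
\]
and
\[
\sum_S\Bigl(\prod_{i\in S}q_i\Bigr)\E_{u,\ell}\|H_S\|^2\le Kr^\eta\prod_{i=1}^m\frac{18q_i^{3\eta}}\eta .
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:one} to $\pi_1$, separately for each value of $\pi_2,\dots,\pi_m$. Apply it to the result in the variable $\pi_2$, and so on. We end with a psd matrix $\Gamma$ of order $r\prod_i(1+q_i^2)$ with $\|\Gamma\|_p\le K\prod_i(9q_i^\eta/\eta)$. The identity in the lemma is linear in $G'$, so it survives the later averages. Hence the conditional mean of $B$ at $z=((u_i,\ell_i))_i$ is $V_z^\top\Gamma V_z$, where now $V_z=\bigotimes_i(e_*+\sqrt{q_i}\,e_{z_i})\otimes I_r$.

Let $H=\Gamma^{1/2}V_z$. Expand the tensor product, and let $H_S$ be the term that takes $\sqrt{q_i}\,e_{z_i}$ exactly for $i\in S$. The sum to be bounded equals $\Tr\Gamma$. By H\"older's inequality, this is at most $\|\Gamma\|_p$ times the order of $\Gamma$ raised to the power $1-1/p\le\eta$.
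\end{proof}

\subsection{From sparse graphs to the clique}

A function on $[q]^m$ has \emph{degree at most $k$} if it is a sum of functions that each depend on at most $k$ coordinates. Let $\Sigma_k(q)$ be the cone of sums of squares of such functions.

\begin{lemma}\label{lem:square}
Let $\Delta$ be an integer with $\log\Delta\ge2^{15}$, and let $k'=\lfloor4m\log\log\Delta/\log\Delta\rfloor$. For each $\pi\in\Sym(\Delta^2)^m$, let $g_\pi\in\Sigma_k(\Delta)$ have mean at most $K$. Choose $\pi$ and $w\in[\Delta]^m$ independently, and define
\[
g(\ell)=\E[g_\pi(w)\mid\pi_i(w_i)=\ell_i\text{ for all }i],\qquad\ell\in[\Delta^2]^m .
\]
Then some $g'\in\Sigma_{k+k'}(\Delta^2)$ satisfies $\E|g-g'|\le3K(\log\Delta)^{-m}$.
\end{lemma}

\begin{proof}
Let $v(w)\in\R^r$ list the values of an orthonormal basis of the functions of degree at most $k$ on $[\Delta]^m$. Then $r\le\min(\Delta^m,2^m\Delta^k)$, and $\|v(w)\|^2=r$ for all $w$ by symmetry. Write $g_\pi=v^\top B(\pi)v$ with $B(\pi)\succeq0$. Then $\Tr B(\pi)=\E g_\pi\le K$.

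Proposition~\ref{prop:root} with $\eta=1/\log\Delta$ gives $\E_{u,\ell}\|H_S\|^2\le K(2304\log\Delta)^m\Delta^{-2|S|}$. Restricting $u$ to $[\Delta]^m$ increases this mean by a factor of at most $\Delta^{|S|}$. Since $w$ and $(\pi_i(w_i))_i$ are independent and uniform, we have $g(\ell)=\E_w\|H(w,\ell)v(w)\|^2$ and $\E g\le K$.

Define $g'$ by the same formula, but keep only the terms $H_S$ with $|S|\le k+k'$. Then $g'\in\Sigma_{k+k'}(\Delta^2)$. The omitted part of $Hv$ has mean square at most
\[
4^m\cdot2^m\Delta^k\cdot K(2304\log\Delta)^m\Delta^{-k-k'-1}\le K(\log\Delta)^{-2m}.
\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

A \emph{pointer system of width $q$} is a tuple $\varphi$ of maps $\varphi_i\colon[q]\to\{0,1,\dots,m\}$, one for each $i\in[m]$. It defines a multigraph $G_\varphi$ on $[m]$, which has an edge named $(i,a)$ between $i$ and $\varphi_i(a)$ whenever $\varphi_i(a)>i$. A point $w\in[q]^m$ selects the set $T(w)$ of all edges named $(i,w_i)$. Fix $\theta\in(0,1]$. For a function $g$ on $[q]^m$, put
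\[
\err_\varphi(g)=\E_w\Bigl[\mathbf 1\{T(w)\text{ is a matching}\}\cdot\bigl|g(w)-(m-\theta-2|T(w)|)\bigr|\Bigr].
\]

\begin{proposition}\label{prop:sparse}
Let $\log\Delta\ge2^{15}$, and suppose $k=d-1-\lfloor16m\log\log\Delta/\log\Delta\rfloor$ is nonnegative. Suppose that for every pointer system $\varphi$ of width $\Delta$ there is a $g\in\Sigma_k(\Delta)$ with $\E g\le K$ and $\err_\varphi(g)\le\zeta$. Then
\[
\theta\le22^m\bigl(\zeta+12K(\log\Delta)^{-m}\bigr).
\]
\end{proposition}

\begin{proof}
Let $\varphi$ have width $\Delta^2$. For each $\pi\in\Sym(\Delta^2)^m$, the restrictions of the maps $\varphi_i\circ\pi_i$ to $[\Delta]$ form a pointer system of width $\Delta$. Let $g_\pi$ be the function supplied for it. By Jensen's inequality, the function $g$ of Lemma~\ref{lem:square} has $\err_\varphi(g)\le\zeta$. The function $g'$ thus shows that the hypothesis passes to width $\Delta^2$. The degree increases by $k'$, and each of $K$ and $\zeta$ increases by at most $3K(\log\Delta)^{-m}$.

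Repeat this step for the widths $\Delta^{2^t}$. The total increase in degree is an integer that is at most
\[
4m\sum_{t\ge0}\frac{t+\log\log\Delta}{2^t\log\Delta}\le\frac{16m\log\log\Delta}{\log\Delta}.
\]
Since $\sum_t3(2^t\log\Delta)^{-m}\le6(\log\Delta)^{-m}$, the bound on the mean never exceeds $2K$. Hence every pointer system of width $q=\Delta^{2^t}$ has a function $g\in\Sigma_{d-1}(q)$ with error at most $\zeta+12K(\log\Delta)^{-m}$.

Take such a $q\ge4m$. Let every $\varphi_i$ take each value in $[m]$ exactly $\lfloor q/(2m)\rfloor$ times, and let it be $0$ otherwise. For each $i$, split $[q]$ into the classes $\varphi_i^{-1}(v)$ for $v>i$ and the class $\{a:\varphi_i(a)\le i\}$. A matching $x$ of $K_m$ picks one class for each $i$. It picks $\varphi_i^{-1}(v)$ if $iv\in x$ with $v>i$, and the last class if there is no such $v$. Let $\Omega_x\subseteq[q]^m$ be the product of the picked classes. These sets are disjoint, and $T(w)$ is a copy of $x$ for $w\in\Omega_x$.

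Put $\bar g(x)=\E[g\mid\Omega_x]$. We can sample a point of every $\Omega_x$ at once by choosing an independent random representative of each class. Once the representatives are fixed, any function of one coordinate $w_i$ is an affine function of $x$. So $\bar g$ is a sum of squares of polynomials of degree at most $d-1$. Let $f(x)=m-\theta-2|x|$, so that $\pE f=-\theta$. Lemma~\ref{lem:pseudo} gives
\[
\theta\le\pE(\bar g-f)\le2^m\max_j\E_j|\bar g-f| .
\]
If $|x|=j$, then $\Omega_x$ has probability at least $2^{-m}(4m)^{-j}$. The weight of $x$ in $\E_j$ is $2^jj!/m^{\underline{2j}}\le(e^2/m)^j$. Therefore $\E_j|\bar g-f|\le(4e)^m\err_\varphi(g)$. Finally, $8e<22$.
\end{proof}

\subsection{The main theorem}

It remains to turn a small relaxation into the functions required by Proposition~\ref{prop:sparse}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $\theta=\Lambda^{-d}$ and $\Delta=\lfloor n/(4m)\rfloor$. Since $\Lambda\ge3$, a large $C$ makes the theorem trivial when $n/d$ is below any given absolute constant. So we may assume that $\log\Delta\ge2^{21}$. Then $n/(32d)\le\Delta\le n/d$ and $\Lambda\le2\log\Delta$.

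Consider a relaxation with error $\varepsilon\le(1-\theta)/m$. For every set $U$ of $m$ vertices, its points satisfy $2x(E[U])\le(m-1)/(1-\varepsilon)\le m-\theta$. Lemma~\ref{lem:factor} gives matrices of order $r\le\sdp(n,\varepsilon)+1$ with
\begin{equation}\label{eq:factor}
\Tr(A_UB_M)=m-\theta-2|M\cap E[U]|,\qquad\Tr B_M\le r,\qquad A_U\preceq mI .
\end{equation}
It suffices to show that $r\ge\Delta^d(\log\Delta)^{-O(d)}$. Let $k$ be as in Proposition~\ref{prop:sparse}, so that
\begin{equation}\label{eq:k}
\Delta^{k+1}\ge\Delta^d(\log\Delta)^{-16m}.
\end{equation}
We may assume that $k\ge0$ and $r\le(3\Delta)^m$, since otherwise we are done. Fix a pointer system $\varphi$ of width $\Delta$.

\smallskip\noindent\emph{A family of perfect matchings.}
Let $q_i=\Delta+\deg_{G_\varphi}(i)$. As $G_\varphi$ has at most $\Delta m$ edges, we have $\sum_iq_i\le3\Delta m$ and hence $\prod_iq_i\le(3\Delta)^m$. We call the elements of $[q_i]$ the \emph{slots} of $i$. The first $\Delta$ slots are \emph{idle}, and the others correspond to the edges of $G_\varphi$ at $i$.

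Choose disjoint sets $V_i\subseteq[n]$ of size $q_i$, and one further vertex for each idle slot. This uses at most $4\Delta m\le n$ vertices. Bijections $\pi_i\colon V_i\to[q_i]$ define a perfect matching $M_\pi$ as follows. For each edge of $G_\varphi$, join the two vertices placed in its slots. Join the vertex in each idle slot to the further vertex of that slot. Match the unused vertices in a fixed way.

Apply Proposition~\ref{prop:root} to $B(\pi)=B_{M_\pi}$, with $K=r$ and $\eta=1/\log(3\Delta)$. We obtain
\begin{equation}\label{eq:R}
\sum_S\sum_{\ell_S}\E_u\|H_S(u_S,\ell_S)\|^2\le R:=r\,\bigl(288\log(3\Delta)\bigr)^m .
\end{equation}

\smallskip\noindent\emph{A square root of the slack.}
Choose $u\in\prod_iV_i$ and $a\in[\Delta]^m$ at random, and let $U=\{u_1,\dots,u_m\}$. For a matching $T$ of $G_\varphi$, let $\ell(T)_i$ be the slot of the edge of $T$ at $i$, or the idle slot $a_i$ if there is no such edge. Define
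\[
F(T)=H(u,\ell(T))A_U^{1/2},\qquad\widehat F(T)=\sum_{T'\subseteq T}(-1)^{|T\setminus T'|}F(T').
\]
If $\pi_i(u_i)=\ell(T)_i$ for all $i$, then $M_\pi$ has exactly $|T|$ edges inside $U$. So \eqref{eq:factor} gives
\[
\|F(T)\|^2=m-\theta-2|T|,\qquad\text{and hence}\qquad\|\widehat F(T)\|\le2^{m/2}\sqrt m\le2^m .
\]

The contribution of $H_S$ to $\widehat F(T)$ cancels unless $S$ meets every edge of $T$. At most $4^m$ pairs $(S,T')$ remain. By the Cauchy--Schwarz inequality,
\[
\E_{u,a}\sum_T\|\widehat F(T)\|^2\le m4^m\sum_S\sum_{\ell_S}N(S,\ell_S)\E_u\|H_S(u_S,\ell_S)\|^2 .
\]
Here $N(S,\ell_S)$ is the expected number, over $a$, of pairs of matchings $T'\subseteq T$ such that $S$ meets every edge of $T$ and $\ell(T')_S=\ell_S$.

To bound it, let $I$ be the set of $i\in S$ for which $\ell_i$ is idle. A pair can exist only if $a_I=\ell_I$, which has probability $\Delta^{-|I|}$. The matching $T'$ is determined by $\ell_S$. Every edge of $T\setminus T'$ meets $I$, so $T\setminus T'$ is determined by choosing at most one edge at each $i\in I$. Thus $N(S,\ell_S)\le\prod_{i\in I}(q_i/\Delta)\le3^m$. By \eqref{eq:R}, we can fix $u$ and $a$ so that
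\begin{equation}\label{eq:mobius}
\sum_T\|\widehat F(T)\|^2\le24^mR .
\end{equation}

\smallskip\noindent\emph{Truncation.}
For $w\in[\Delta]^m$, let $F_{\le}(w)$ be the sum of $\widehat F(T)$ over the matchings $T\subseteq T(w)$ with at most $k$ edges. Let $F_>(w)$ be the sum over the larger ones. Each sum has at most $2^m$ terms. For a matching $T$, the event $T\subseteq T(w)$ depends on $|T|$ coordinates and has probability $\Delta^{-|T|}$. Hence $g=\|F_\le\|^2$ lies in $\Sigma_k(\Delta)$ and satisfies $g\le16^m$. By \eqref{eq:mobius}, we also have $\E\|F_>\|^2\le48^mR\Delta^{-k-1}$.

If $T(w)$ is a matching, then $F_\le(w)+F_>(w)=F(T(w))$ by M\"obius inversion. Consequently
\[
\err_\varphi(g)\le(4^m+\sqrt m)\E\|F_>\|\le56^m\bigl(R\Delta^{-k-1}\bigr)^{1/2}.
\]
This holds for every $\varphi$, so Proposition~\ref{prop:sparse} yields
\[
\theta\le1232^m\bigl(R\Delta^{-k-1}\bigr)^{1/2}+12\,(352/\log\Delta)^m .
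\]
Since $m\ge2d$ and $\log\Delta\ge2^{21}$, the last term is at most $\frac12(2\log\Delta)^{-d}\le\theta/2$. Therefore $R\ge\theta^22^{-O(d)}\Delta^{k+1}$. Together with \eqref{eq:k} and the definition of $R$, this gives $r\ge\Delta^d(\log\Delta)^{-O(d)}$.
\end{proof}

\section{The odd set inequalities revisited}

We now prove Theorem~\ref{thm:upper}. In this section $d\ge3$ and $n\ge8d$, and all implied constants are absolute. The starting point is a certificate in one variable.

\begin{lemma}\label{lem:univariate}
For $1\le s\le2d-1$, there are real polynomials $p_1,p_2$ of degree at most $d$ such that $s-j=p_1(j)^2+p_2(j)^2$ for $j=0,\dots,s$.
\end{lemma}

\begin{proof}
Let $P(y)=\prod_{i=1}^{2d-1}(1-y/i)$. We have $P(y)>1$ for $y<0$ and $P(y)<0$ for $y>2d-1$. For an integer $0\le a\le2d-2$ and $y\in[a,a+1]$, we have $|P(y)|\le a!\,(2d-1-a)!/(2d-1)!\le1$. So $y(1-P(y))$ is nonnegative on $\R$, and hence is a sum of two squares of polynomials of degree at most $d$. It equals $y$ at $0,\dots,2d-1$. Substitute $y=s-j$.
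\end{proof}

To compress this certificate, we use the following data structure.

\begin{lemma}[{\citealp{BMRV}}]\label{lem:probe}
Let $0<\gamma\le1/4$. The subsets with at most $K$ elements of a universe of size $N$ can be encoded by $O(K\gamma^{-2}\log N)$ bits so that the following holds. Given any element, a randomized algorithm reads one bit of the encoding and decides membership with error probability at most $\gamma$.
\end{lemma}

Write $d=b_1+\dots+b_L$ as follows. If $d\le5$, take $d$ parts equal to $1$. Otherwise write $d=4b+c$ with $2\le c\le5$, and take four parts equal to $b$ and $c$ parts equal to $1$. In both cases $L\le9$, each value that occurs does so at least twice, and $4b_l-1\le d$ for all $l$. Put $b_{L+l}=b_l$.

For $S\subseteq[n]$, let $X_S(M)$ be $1$ if $S$ is a union of edges of the perfect matching $M$, and $0$ otherwise. At most $(en/(2b))^b$ sets with $|S|\le2b$ have $X_S(M)=1$. For each value $b$ in our list, encode this family of sets by Lemma~\ref{lem:probe}, with $\gamma$ to be chosen later. Let $\cB_b$ consist of the bits of the encoding, their negations, and the constants $0$ and $1$, all viewed as functions of $M$. For each $S$ with $|S|\le2b$, the query algorithm gives a random function $Z_{b,S}\in\cB_b$ with
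\[
\Pr[Z_{b,S}(M)\ne X_S(M)]\le\gamma\qquad\text{for every }M .
\]
We choose these functions independently. We take $Z_{b,\emptyset}=1$, and $Z_{b,S}=0$ when $|S|$ is odd.

Let $V$ be the span of the products $h_1\cdots h_L$ with $h_l\in\cB_{b_l}$. Since $\prod_{l\le L}b_l^{b_l}\ge(d/L)^d$,
\begin{equation}\label{eq:dim}
\dim V\le2^{O(d)}\gamma^{-18}(n/d)^d(\log n)^9 .
\end{equation}

A \emph{tuple} is a sequence $\mathbf S=(S_1,\dots,S_{2L})$ of vertex sets with $|S_l|\le2b_l$. Put $X(\mathbf S)=\prod_lX_{S_l}$ and $Z(\mathbf S)=\prod_lZ_{b_l,S_l}$. We extend $X$ and $Z$ linearly to formal combinations $\kappa$ of tuples, and write $|\kappa|$ for the sum of the absolute values of the coefficients.

Fix two distinct positions. Let $[S,S']$ denote the tuple with entries $S,S'$ in these positions and $\emptyset$ elsewhere. For a set $T$ of size $2t$, put
\[
\langle T\rangle_a=\binom ta^{-1}\sum_{S\subseteq T,\ |S|=2a}[S,T\setminus S].
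\]
A \emph{relation} is a combination of one of the following two forms, whenever the size limits allow it:
\begin{align}
&[S,S']-[S,S'\setminus S],&&S\cap S'\ne\emptyset,\label{eq:R1}\\
&\langle T\rangle_a-\langle T\rangle_{a+1},&&0\le a<t.\label{eq:R2}
\end{align}
Every relation $\rho$ has $X(\rho)=0$. For \eqref{eq:R2}, this is because $X(\langle T\rangle_a)=X_T$. A relation involves at most $4\max_lb_l-1\le d$ vertices, so there are at most $2^{O(d)}(n/d)^d$ relations. For the same reason, $Z(\rho)$ involves at most $2^{d+1}$ of the functions $Z_{b,S}$ and is bounded by $2^d$ in absolute value. Hence at every $M$,
\[
\E Z(\rho)^2\le\delta^2,\qquad\text{where }\delta=(2\cdot8^d\gamma)^{1/2}.
\]

Let $\cC$ be the convex cone generated by the squares of elements of $V$ and by the nonnegative functions
\begin{equation}\label{eq:generators}
x_e,\qquad\delta+\E Z_{b_1,e}-x_e,\qquad\delta^2-\E Z(\rho)^2,
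\end{equation}
where $e$ ranges over edges and $\rho$ over relations. The next proposition says that symmetric identities survive the compression, up to an error that $\cC$ can certify. We prove it in Section~\ref{sec:derive}.

\begin{proposition}\label{prop:derive}
Let $U\subseteq[n]$ have size $2s+1\le4d-1$. Let $\kappa$ be a combination of tuples of subsets of $U$ that is invariant under the permutations of $U$. If $X(\kappa)=0$, then $2^{O(d)}|\kappa|\delta\pm\E Z(\kappa)\in\cC$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $|U|=2s+1$ with $1\le s\le2d-1$, and put $j(M)=|M\cap E[U]|$. Let $\mathbf a=(a_1,\dots,a_{2L})$ be an integer vector with $0\le a_l\le b_l$ and sum $t\le s$. Define
\begin{equation}\label{eq:orbit}
O_{\mathbf a}=\binom{t}{a_1,\dots,a_{2L}}^{-1}\sum\mathbf S ,
\end{equation}
where the sum is over the tuples of disjoint subsets of $U$ with $|S_l|=2a_l$. Then $X(O_{\mathbf a})=\binom jt$.

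On $\{0,\dots,s\}$, expand the polynomials of Lemma~\ref{lem:univariate} as $p_i(j)=\sum_{t\le\min(d,s)}c_{i,t}\binom jt$. The coefficients are finite differences, so $|c_{i,t}|\le2^t\sqrt s$. For each such $t$, choose a vector $\mathbf a(t)$ with sum $t$ that is supported on the first $L$ positions. Then $\tilde p_i=\sum_tc_{i,t}Z(O_{\mathbf a(t)})$ is a random element of $V$.

In the square $\tilde p_i^2$, place the second factor in positions $L+1,\dots,2L$. This gives
\[
s-\sum_{e\in E[U]}Z_{b_1,e}-\tilde p_1^2-\tilde p_2^2=Z(\kappa)
\]
for a combination $\kappa$ that is invariant under the permutations of $U$. There are at most $2^{2L|U|}$ tuples of subsets of $U$, so $|\kappa|\le2^{O(d)}$. Lemma~\ref{lem:univariate} says that $X(\kappa)=0$.

Apply Proposition~\ref{prop:derive}. Then add $\E(\tilde p_1^2+\tilde p_2^2)\in\cC$, and add the second generator in \eqref{eq:generators} for each $e\in E[U]$. We find that $s-j+2^{O(d)}\delta\in\cC$. Choosing $\gamma=2^{-C'd}$ for a large absolute constant $C'$, we get $s-j+1/(4d)\in\cC$.

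Let $v(M)$ list the values of a basis of $V$. Let $B_M$ be the direct sum of $v(M)v(M)^\top$ and the diagonal matrix of the values of \eqref{eq:generators}. Every element of $\cC$ has the form $M\mapsto\Tr(AB_M)$ with $A\succeq0$. By Lemma~\ref{lem:factor} and \eqref{eq:dim}, there is a relaxation of size at most $(Cn/d)^d(\log n)^9$ whose points $x$ are nonnegative, satisfy the degree equations, and satisfy
\[
x(E[U])\le s+\frac1{4d}\qquad\text{whenever }|U|=2s+1\text{ and }1\le s\le2d-1 .
\]
For $s\ge2d$, nonnegativity and the degree equations give $x(E[U])\le s+1/2$. In both cases $\frac{4d}{4d+1}\,x(E[U])\le s$. By the theorem of \citet{Edm}, the point $\frac{4d}{4d+1}\,x$ is thus a convex combination of matchings. Each of them extends to a perfect matching of $K_n$. So the relaxation approximates within a factor $1-1/(4d+1)$.
\end{proof}

\subsection{Certificates for symmetric identities}\label{sec:derive}

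A \emph{multiple} of a relation is obtained by putting fixed sets into its $2L-2$ unused positions.

\begin{lemma}\label{lem:multiple}
If $\rho'$ is a multiple of a relation $\rho$, then $X(\rho')=0$ and $\delta\pm\E Z(\rho')\in\cC$.
\end{lemma}

\begin{proof}
The first claim is clear. Each value in the list $b_1,\dots,b_L$ occurs at least twice. So we can split the $2L$ positions into two groups, each with sizes $b_1,\dots,b_L$, such that the first group contains both positions of $\rho$. Write $Z(\rho')=g\phi\psi$. Here $g=Z(\rho)$, the product over the rest of the first group is $\phi$, and the product over the second group is $\psi$. The functions $1$, $g$, $g\phi$ and $\psi$ all lie in $V$. Since $\phi$ and $\psi$ take values in $\{0,1\}$,
\[
2\delta(\delta\pm g\phi\psi)=(g\phi\pm\delta\psi)^2+(g-g\phi)^2+\delta^2(1-\psi)^2+(\delta^2-g^2).
\]
After taking expectations, every term on the right lies in $\cC$.
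\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:derive}]
By Lemma~\ref{lem:multiple}, it suffices to reduce $\kappa$ to zero by subtracting multiples of relations, with coefficients of total absolute value $2^{O(d)}|\kappa|$.

In each tuple, replace every $S_l$ by $S_l\setminus(S_1\cup\dots\cup S_{l-1})$. This takes at most $\binom{2L}2$ applications of \eqref{eq:R1} per tuple, and it commutes with the permutations of $U$. We may discard tuples with an entry of odd size, since both $X$ and $Z$ vanish on them. By invariance, what remains is a combination of the orbit sums $O_{\mathbf a}$ of \eqref{eq:orbit}. Its coefficients have total absolute value at most $(2L)^s|\kappa|$.

Suppose $\mathbf a'$ arises from $\mathbf a$ by moving one unit between two positions. Group the tuples by the union $T$ of these two entries and by their other entries. This writes $O_{\mathbf a}-O_{\mathbf a'}$ as a sum of at most $(2L)^{|U|}$ multiples of relations \eqref{eq:R2}, each with a coefficient of absolute value at most $1$. Any two admissible vectors with the same sum $t\le s$ are connected by at most $s$ such moves. We can therefore reduce to $\sum_t\lambda_tO_{\mathbf a(t)}$, with one fixed vector $\mathbf a(t)$ for each sum $t\le s$.

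None of these steps changes the value of $X$. Hence $\sum_t\lambda_t\binom jt=0$ for every value $j$ of $|M\cap E[U]|$. Since $n\ge2|U|$, all of the values $0,\dots,s$ occur. The functions $\binom jt$ with $t\le s$ are linearly independent on these values, so every $\lambda_t$ is zero.
\end{proof}

\end{document}
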